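\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sv}{\mathsf{v}}
\newtheorem{theo}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}

\title{Berry--Esseen theorems for Euclid's algorithm with a fixed prime denominator and for the binary algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be the number of steps of a Euclidean algorithm or, more generally, a non-negative integer-valued additive cost of moderate growth. For the classical algorithm, we prove that $K(a/p)$ is asymptotically Gaussian when the prime $p$ is fixed and only $a$ is random, with error $O(\log\log p/\sqrt{\log p})$. For the binary algorithm on random inputs up to $N$, we prove a Gaussian law with the optimal error $O(1/\sqrt{\log N})$. Both results are reduced to a Berry--Esseen bound for a Markov chain satisfying a drift condition. The first one also uses expansion in $\mathrm{SL}_2(\F_p)$. As an example, we obtain for prime denominators the normal law for modular symbols conjectured by Mazur and Rubin.
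\end{abstract}

\section{Introduction}

Let $0<a<q$ be coprime integers, and let $a/q=[0;a_1,\dots,a_\ell]$, with $a_\ell\ge2$, be the continued fraction computed by Euclid's algorithm. Given non-negative integers $c(k)=O(1+\log k)$, $k\ge1$, not all zero, define the cost
\[
K(a/q):=\sum_{i=1}^{\ell}c(a_i).
\]
For $c\equiv1$ this is the number of divisions.

The binary algorithm acts on pairs $(z_1,z_2)$ of odd positive integers and stops when $z_1=z_2$. A step first exchanges the two numbers if $z_1<z_2$; we put $\epsilon=1$ in that case and $\epsilon=0$ otherwise. It then replaces $z_1$ by the odd number $(z_1-z_2)/2^k$. Given non-negative integers $c(k,\epsilon)=O(k)$, not all zero, let $K(v,u)$ be the total cost of the steps performed on the input $(v,u)$. The choices $c=1$, $c=k$ and $c=\epsilon$ count subtractions, shifts and exchanges.

With $\Phi$ the standard normal distribution function, write
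\[
\cD(Z;\sm,\sv):=\sup_{u\in\R}\Bigl|\P\Bigl\{\frac{Z-\sm}{\sqrt{\sv}}\le u\Bigr\}-\Phi(u)\Bigr|.
\]
Our aim is to establish two bounds, in which $\mu,\tau>0$ depend on the algorithm and on $c$. For $p$ prime and $a$ uniform in $\{1,\dots,p-1\}$,
\begin{equation}\tag{BE1}\label{BE1}
\cD\bigl(K(a/p);\mu\log p,\tau^2\log p\bigr)=O\Bigl(\frac{\log\log p}{\sqrt{\log p}}\Bigr).
\end{equation}
For $(v,u)$ uniform among the odd pairs with $1\le u<v\le N$,
\begin{equation}\tag{BE2}\label{BE2}
\cD\bigl(K(v,u);\mu\log N,\tau^2\log N\bigr)=O\Bigl(\frac1{\sqrt{\log N}}\Bigr).
\end{equation}

We borrow the scheme that Herv\'e, Ledoux and Patilea \cite{HLP} built on Pfanzagl's method \cite{Pfa}. An $M$-estimator is defined implicitly, but the event that it lies below a threshold can be bracketed by events involving an additive functional of a Markov chain, chosen according to that threshold. Fourier kernels acting on spaces weighted by a drift function $V$ then give bounds that are uniform in this choice. The cost $K$ is in a similar position, because its number of terms is defined implicitly. To a threshold $m$ we attach a variable $S_m$, the logarithmic size consumed by a model chain when its cost reaches $m$. Three properties are needed:
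\begin{itemize}
\item[(a)] a Berry--Esseen bound for $S_m$;
\item[(b)] a concentration bound for $S_m$, weighted by $V^{1/2}$;
\item[(I)] asymptotic independence of the two ends of the expansion of $a/p$.
\end{itemize}
For the binary algorithm, (b) absorbs the arithmetic remainder without logarithmic loss. Property (I) is needed for a fixed denominator, since a random real number only models half of the expansion.

Section~\ref{s2} contains the inversion step. Properties (a) and (b) are proved in Section~\ref{s3}, for a class of chains covering both algorithms. Our chains are not geometrically ergodic in total variation, so we use weighted Lipschitz spaces. On the other hand they have exponential moments, so analytic perturbation replaces the Keller--Liverani theorem used in \cite{HLP}. Sections~\ref{s4} and~\ref{s5} give the main statement:
\begin{itemize}
\item[(R)] \emph{The bounds \eqref{BE1} and \eqref{BE2} hold for all the costs above, and the variance of $K(a/p)$ is equivalent to $\tau^2\log p$.}
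\end{itemize}
We know of no earlier limit law for $K$ in either setting. Section~\ref{s6} applies (I) to modular symbols. Two technical proofs are placed in the appendices.

We end this section with the earlier literature. When both $a$ and $q\le N$ are random, Hensley \cite{Hensley} proved that the number of divisions is asymptotically normal. Baladi and Vall\'ee \cite{BV} obtained the optimal rate and general costs through Dolgopyat-type estimates; see also \cite{Mor15,KLL}. These proofs depend on the average over $q$. For fixed $q$, the mean number of divisions was found by Heilbronn \cite{Heil} and Porter \cite{Por}, and Bykovskii \cite{Byk} bounded the variance by $O(\log q)$. Tail estimates for other digit statistics are given in \cite{ABH}. For the binary algorithm \cite[\S4.5.2]{Knuth}, Brent \cite{Brent} proposed a heuristic model, and Vall\'ee \cite{Val} and Morris \cite{Mor16} determined the leading term of the mean. The normal law for modular symbols conjectured in \cite{MR} was proved on average over the denominator by Petridis and Risager \cite{PR}, and the variance for prime denominators was obtained in \cite{BFKMMS}. The idea of linking the two ends of a continued fraction through the Bourgain--Gamburd method \cite{BG} is not ours. It comes from the work of Moshchevitin, Murphy and Shkredov on Zaremba's conjecture \cite{MMS,Shk}.

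\section{The inversion step}\label{s2}

\subsection{The result}

Let $K$ be an integer-valued random variable and let $\{S_m\}_{m\ge1}$ be real random variables, possibly on another probability space.

\medskip\noindent\textbf{Assumptions.} For some $h,\sigma,B>0$ and $y\ge1$:
\begin{itemize}
\item[(A1)] $\cD(S_m;mh,m\sigma^2)\le B/\sqrt m$ for all $m\ge1$;
\item[(A2)] $|\P\{K\ge m\}-\P\{S_m\le y\}|\le B/\sqrt y$ for all integers $m\in[y/2h,2y/h]$.
\end{itemize}
Condition (A2) plays the part of the bracketing in \cite{HLP}. It holds with no error for a renewal counting process, and in that case the next statement is classical \cite{Eng}.

\begin{theo}\label{T1}
Under \textup{(A1)--(A2)}, $\cD(K;y/h,\sigma^2y/h^3)\le C/\sqrt y$, where $C$ depends only on $h,\sigma,B$.
\end{theo}

Three elementary properties of $\cD$ will also be used.
\begin{itemize}
\item[(D1)] If $|Z-Z'|\le r$ outside an event of probability $\eta$, then $\cD(Z';\sm,\sv)\le\cD(Z;\sm,\sv)+r/\sqrt{\sv}+\eta$.
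\item[(D2)] Replacing $(\sm,\sv)$ by $(\sm',\sv')$ changes $\cD$ by $O(|\sm-\sm'|/\sqrt{\sv}+|\sv-\sv'|/\sv)$.
\item[(D3)] If $Z'$ is an independent copy of $Z$, then $\cD(Z+Z';2\sm,2\sv)\le2\cD(Z;\sm,\sv)$.
\end{itemize}

\subsection{Proof of Theorem \ref{T1}}

We may assume that $y$ is large. For $m$ as in (A2), put
\[
u_m:=\frac{m-y/h}{\sqrt{\sigma^2y/h^3}},\qquad r_m:=\sqrt{\frac y{hm}}\in[2^{-1/2},2^{1/2}].
\]
Then $(mh-y)/(\sigma\sqrt m)=r_mu_m$, so $\P\{K<m\}=\Phi(r_mu_m)+O(y^{-1/2})$. Since $|r_m-1|\le C|u_m|/\sqrt y$,
\[
|\Phi(r_mu_m)-\Phi(u_m)|\le Cu_m^2e^{-u_m^2/4}/\sqrt y\le C/\sqrt y .
\]
The points $u_m$ have spacing $O(y^{-1/2})$, and the extreme ones are of order $\pm\sqrt y$. Monotonicity extends the estimate to all of $\R$. \qed

\section{A Berry--Esseen bound for the model chain}\label{s3}

\subsection{The model}

Let $\cG$ be a countable family of invertible $2\times2$ matrices with non-negative entries, called letters. A word acts through the product of its letters. For a row vector $(\alpha,\beta)\in(0,\infty)^2$ and a word $g$, write $(\alpha_g,\beta_g):=(\alpha,\beta)g$. The quantities
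\[
\phi_g:=\log\frac{\alpha_g}{\beta_g},\qquad P_g:=\frac{\alpha\beta}{\alpha_g\beta_g},\qquad \xi_g:=-\log P_g
\]
are functions of $x:=\log(\alpha/\beta)$ alone. For $(\alpha,\beta)=(e^x,1)$, the derivatives of $\log\alpha_g$ and $\log\beta_g$ lie in $[0,1]$. Hence, whatever the length of the word,
\begin{equation}\label{lip}
|\phi_g'|\le1,\qquad|\xi_g'|\le1 .
\end{equation}
Put $V(x):=e^{|x|/2}$, $W:=V^{1/2}$ and $Qf:=\sum_{g\in\cG}P_g\,f\circ\phi_g$.

\medskip\noindent\textbf{Assumption $(\mathcal M)$.} On some closed interval $E$ stable under every $\phi_g$:
\begin{itemize}
\item[(M1)] $\sum_{g\in\cG}P_g=1$ and $\sum_{g\in\cG}P_g|\phi_g'|<1$.
\item[(M2)] $\sum_{g\in\cG}P_g^{3/4}\,V\circ\phi_g\le CV$, and $QV\le\varrho V$ outside a compact set, for some $\varrho<1$.
\item[(M3)] For each letter $g$, the map $\phi_g$ has a fixed point $x^g$ that attracts all of $E$. The ratio $\xi_g(x^g)/\xi_{g'}(x^{g'})$ is irrational for some letters $g,g'$.
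\end{itemize}
Note that $\xi_g(x^g)$ is twice the logarithm of the Perron root of $g$.

A cost is a family of non-negative integers $c(g)$, $g\in\cG$, such that $c(g)\le C(1+\xi_g(x))$ on $E$. After division by a constant, we assume that its values have greatest common divisor $1$.

Start from a random vector $(\alpha_0,\beta_0)$ and a random integer $K_0\ge0$. Write $X_n:=\log(\alpha_n/\beta_n)$ and $T_n:=\log(\alpha_n\beta_n)$. We require $X_0\in E$ and
\begin{equation}\label{start}
\E\bigl[e^{\eta(|T_0|+K_0)}W(X_0)\bigr]<\infty\quad\text{for some }\eta>0 .
\end{equation}
At step $n\ge1$, draw the letter $g_n=g$ with probability $P_g(X_{n-1})$, and set
\[
(\alpha_n,\beta_n):=(\alpha_{n-1},\beta_{n-1})g_n,\qquad K_n:=K_{n-1}+c(g_n).
\]
Thus $\{X_n\}$ is a Markov chain with kernel $Q$, and $T_n-T_{n-1}=\xi_{g_n}(X_{n-1})>0$. For $m\ge1$, define
\[
\nu(m):=\min\{n\ge0:K_n\ge m\},\qquad S_m:=T_{\nu(m)},\qquad Y_m:=X_{\nu(m)}.
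\]
By (M2), the chain returns infinitely often to a compact set, on which a given letter of positive cost has probability bounded below. So $\nu(m)$ is almost surely finite.

\subsection{A preliminary statement}

\begin{theo}\label{T2}
Under $(\mathcal M)$, there are $h,\sigma,\varepsilon,B>0$ such that, for all $m\ge1$ and $y\in\R$,
\begin{itemize}
\item[\textup{(a)}] $\cD(S_m;mh,m\sigma^2)\le B/\sqrt m$;
\item[\textup{(b)}] $\E[W(Y_m)e^{-|S_m-y|/4}]\le B/\sqrt m$;
\item[\textup{(c)}] $\E[\exp(\varepsilon|S_m-mh|/\sqrt m)]\le B$.
\end{itemize}
\end{theo}

Let $\cB$ be the Banach space of locally Lipschitz functions $f:E\to\mathbb C$ with
\[
\|f\|:=\sup|f|/W+\operatorname{ess\,sup}|f'|/W<\infty .
\]
It contains $1$ and $W$. The theorem rests on the following analogue of \cite[Lemma 1]{HLP}.

\begin{lem}\label{L1}
There are $\delta>0$, $\rho<1$ and a holomorphic function $\psi$ on $\{|s|<\delta\}$, with $\psi(0)=0$, $h:=\psi'(0)>0$ and $\sigma^2:=\psi''(0)>0$, such that for each $f\in\cB$
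\begin{equation}\label{exp}
\E[e^{sS_m}f(Y_m)]=e^{m\psi(s)}L_f(s)+r_{f,m}(s).
\end{equation}
Here $L_f$ and $r_{f,m}$ are holomorphic, $L_f$ is bounded and $|r_{f,m}|\le C_f\rho^m$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{T2}]
Taking $f=1$ and $s=0$ gives $L_1(0)=1$ and $r_{1,m}(0)=0$. Therefore $|r_{1,m}(s)|\le C|s|\rho^m$. Choose $t_0>0$ so small that $\operatorname{Re}\psi(it)\le-\sigma^2t^2/4$ for $|t|\le t_0$. For such $t$, Taylor's formula gives
\[
\bigl|\E e^{it(S_m-mh)}-e^{-m\sigma^2t^2/2}\bigr|\le C(|t|+m|t|^3)e^{-m\sigma^2t^2/4}+C|t|\rho^m .
\]
Divide by $|t|$ and integrate over $[-t_0,t_0]$. Esseen's smoothing inequality \cite[XVI.3]{Fel} yields (a).

Let $\chi\ge1_{[0,1]}$ be a continuous integrable function whose Fourier transform is supported in $[-t_0,t_0]$. By \eqref{exp} with $f=W$,
\[
\E[W(Y_m)\chi(S_m-y)]\le C\int_{-t_0}^{t_0}\bigl(e^{-m\sigma^2t^2/4}+\rho^m\bigr)\,dt\le\frac C{\sqrt m},
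\]
uniformly in $y$. Summing over integer translates of $y$ gives (b). Finally, (c) follows from \eqref{exp} with $f=1$ and $s=\pm\delta/(2\sqrt m)$.
\end{proof}

\subsection{Proof of Lemma \ref{L1}}

$\bullet$ \emph{The Fourier kernels.} Write $[j]_z:=z+\dots+z^j$, with $[0]_z=0$. For $|s|<\delta$ and $|z|<1+\delta$, set
\[
Q(s,z)f:=\sum_gP_ge^{s\xi_g}z^{c(g)}f\circ\phi_g,\qquad R(s,z)f:=\sum_gP_ge^{s\xi_g}[c(g)]_z\,f\circ\phi_g .
\]
If $\delta$ is small, the factors multiplying $P_g$ are $O(P_g^{-1/8})$. The Cauchy--Schwarz inequality and (M1)--(M2) give $\sum_gP_g^{7/8}\,W\circ\phi_g\le CW$. Together with \eqref{lip}, this shows that both families are uniformly bounded on $\cB$. They are holomorphic in $(s,z)$ after evaluation at any point of $E$, hence holomorphic in operator norm. The next lemma is proved in Appendix~\ref{aA}.

\begin{lem}\label{L2}
The kernel $Q$ has an invariant probability $\pi$ with $\pi(V)<\infty$, and $\|Q^nf-\pi(f)\|\le C\varrho_0^n\|f\|$ for some $\varrho_0<1$. For $|z|\le1$, the essential spectral radius of $Q(0,z)$ on $\cB$ is less than $1$.
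\end{lem}

Since every $P_g$ is positive, the support of $\pi$ is stable under every $\phi_g$. By (M3) it contains all the points $x^g$.

\medskip
$\bullet$ \emph{The spectrum of $Q(0,z)$ for $|z|\le1$.} A spectral value $\zeta$ with $|\zeta|\ge1$ is an eigenvalue. Let $f$ be an eigenfunction. Then $|f|\le Q^n|f|\to\pi(|f|)$. So $|f|\le\pi(|f|)$ everywhere, with equality on the support of $\pi$. For $x$ in this support, $\zeta f(x)$ is a convex combination, with positive weights, of the numbers $z^{c(g)}f(\phi_g(x))$, whose moduli are at most $|f(x)|$. These numbers are therefore all equal to $\zeta f(x)$. Taking $x=x^g$, we find $z^{c(g)}=\zeta$ for every letter $g$.

This is impossible if $|z|<1$, and it forces $z=1$ if $\zeta=1$. Hence $Q(0,z)$ has spectral radius less than $1$ for $|z|<1$, and $I-Q(0,z)$ is invertible for $|z|\le1$, $z\ne1$.

Near $(0,1)$, the operator $Q(s,z)$ has a simple isolated eigenvalue $\lambda(s,z)$ close to $1$, and $\partial_z\lambda(0,1)=\bar c:=\pi(\sum_gP_gc(g))>0$. The equation $\lambda(s,z)=1$ thus defines a holomorphic function $z=e^{-\psi(s)}$, with $\psi(0)=0$. By compactness, there is $\rho<1$ such that, for small $s$, the map $z\mapsto(I-Q(s,z))^{-1}$ is holomorphic near $\{|z|\le1/\rho\}$, except for a simple pole at $e^{-\psi(s)}$.

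\medskip
$\bullet$ \emph{Proof of \eqref{exp}.} We have $\nu(m)=0$ when $m\le K_0$, and $\nu(m)=n+1$ when $K_n<m\le K_{n+1}$. By the Markov property,
\begin{multline*}
\sum_{m\ge1}z^m\,\E[e^{sS_m}f(Y_m)]=\E\bigl[[K_0]_z\,e^{sT_0}f(X_0)\bigr]\\
+\E\Bigl[z^{K_0}e^{sT_0}\bigl((I-Q(s,z))^{-1}R(s,z)f\bigr)(X_0)\Bigr].
\end{multline*}
All series converge absolutely for $|z|\le1/2$ and small $s$, because $Q(\operatorname{Re}s,1/2)$ has spectral radius less than $1$. By \eqref{start}, if $\rho$ is close enough to $1$, the right-hand side extends to $|z|\le1/\rho$ with at most the simple pole found above. Cauchy's formula on the circle $|z|=1/\rho$ gives \eqref{exp}, after a reduction of $\delta$.

\medskip
$\bullet$ \emph{Positivity of $h$ and $\sigma^2$.} Choose $f_s\in\cB$, holomorphic in $s$, with $f_0=1$ and $Q(s,e^{-\psi(s)})f_s=f_s$. Let $w$ be its derivative at $0$, and put $\theta_g:=\xi_g-hc(g)$. One differentiation gives
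\[
\sum_gP_g(\theta_g+w\circ\phi_g)=w .
\]
Integrating against $\pi$, we obtain $h\bar c=\pi(\sum_gP_g\xi_g)>0$. A second differentiation gives
\[
\sigma^2\bar c=\pi\Bigl(\sum_gP_g\bigl(\theta_g^2+2\theta_g\,w\circ\phi_g\bigr)\Bigr)=\pi\Bigl(\sum_gP_g\bigl(\theta_g+w\circ\phi_g-w\bigr)^2\Bigr).
\]
The last equality uses the previous identity and $\pi(w^2)\le C\pi(V)<\infty$. If $\sigma^2=0$, each square vanishes on the support of $\pi$. At $x^g$ this reads $\xi_g(x^g)=hc(g)$. As the $c(g)$ are integers, this contradicts (M3). \qed

\section{A Berry--Esseen theorem for the binary algorithm}\label{s4}

Let $\Omega_N$ be the set of odd pairs $(v,u)$ with $1\le u<v\le N$. Its cardinality is $N^2/8+O(N)$.

\begin{theo}\label{T3}
For each cost $c(k,\epsilon)$ as in the Introduction, there are $\mu,\tau>0$ such that \eqref{BE2} holds under the uniform law on $\Omega_N$. It also holds, with the same $\mu,\tau$, under the uniform law on the coprime pairs of $\Omega_N$.
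\end{theo}

Since $K$ is integer-valued, this rate cannot be improved.

\begin{proof}
As in \cite{Val,Mor16}, we run the algorithm backwards. A pair of odd positive integers $(z_1,z_2)$ has exactly one antecedent under a step of each type. It is $(2^kz_1+z_2,z_2)$ for the type $(k,0)$, and $(z_2,2^kz_1+z_2)$ for the type $(k,1)$. Under these substitutions, the coefficients of a linear form $\alpha z_1+\beta z_2$ become
\[
(2^k\alpha,\alpha+\beta)\qquad\text{and}\qquad(2^k\beta,\alpha+\beta),
\]
respectively. We take these maps as letters, with $E=\R$.

Let us check $(\mathcal M)$. We have
\[
P_{k,0}=\frac{2^{-k}\beta}{\alpha+\beta},\qquad P_{k,1}=\frac{2^{-k}\alpha}{\alpha+\beta},\qquad \phi_{k,0}(x)=\phi_{k,1}(-x)=k\log2-\log(1+e^{-x}).
\]
Hence $\sum P_g=1$ and $\sum P_g|\phi_g'|=(\alpha^2+\beta^2)/(\alpha+\beta)^2<1$. The bound $|\phi_{k,\epsilon}(x)|\le|x|+(k+1)\log2$ gives the first part of (M2). By dominated convergence, it also gives $QV(x)/V(x)\to\sum_k2^{-3k/2}<1$ as $|x|\to\infty$. The letter $(k,0)$ acts on $\beta/\alpha$ by the contraction $r\mapsto(1+r)/2^k$, and the letter $(k,1)$ is a primitive matrix, so the attracting fixed points exist. The letters $(1,0)$ and $(2,1)$ have Perron roots $2$ and $(1+\sqrt{17})/2$. No positive power of the latter is rational, which proves (M3).

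On $\Omega_N$ the first step has some type $(k,0)$, after which $v=2^kz_1+z_2$. Accordingly, we start the chain from $(\alpha_0,\beta_0,K_0)=(2^k,1,c(k,0))$ with probability $2^{-k}$. Condition \eqref{start} holds.

Consider a finite sequence of step types beginning with some $(k,0)$, and let $(\alpha,\beta)$ be the vector it leads to. The chain follows this sequence with probability $1/(\alpha\beta)$. The inputs of $\Omega_N$ whose execution begins with it are in bijection with the odd positive solutions of $\alpha z_1+\beta z_2\le N$. Define
\[
\Theta(a,b):=8ab\cdot\#\{(z_1,z_2)\text{ odd and positive}:az_1+bz_2\le1\}.
\]
An input with $K\ge m$ has a unique shortest initial sequence of steps of cost at least $m$. Summing over these sequences, we get the exact identity
\begin{equation}\label{exact}
\#\{(v,u)\in\Omega_N:K\ge m\}=\frac{N^2}8\,\E\Bigl[\Theta\Bigl(\frac{\alpha_{\nu(m)}}N,\frac{\beta_{\nu(m)}}N\Bigr)\Bigr].
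\end{equation}

If $a+b>1$, then $\Theta(a,b)=0$. Otherwise, tiling the quadrant by squares of side $2$ centred at the odd points gives the bracketing
\[
(1-a-b)^2\le\Theta(a,b)\le(1+a+b)^2 .
\]
Thus $\Theta=0$ when $ab>1$, and $|\Theta-1|\le3\min(1,a+b)\le3(a+b)^{1/2}$ in all cases.

Put $y:=2\log N$. In \eqref{exact} we have $ab=e^{S_m-y}$ and $a+b\le2\sqrt{ab}\,V(Y_m)$. Consequently
\[
\bigl|\Theta-1_{\{S_m\le y\}}\bigr|\le3\sqrt2\,W(Y_m)\,e^{-|S_m-y|/4}.
\]
By Theorem~\ref{T2}(b),
\[
|\P\{K\ge m\}-\P\{S_m\le y\}|\le C/\sqrt m+C/N .
\]
So (A2) holds, and (A1) is Theorem~\ref{T2}(a). Theorem~\ref{T1} gives \eqref{BE2}, with $\mu=2/h$ and $\tau^2=2\sigma^2/h^3$.

Finally, $K(dv,du)=K(v,u)$ for odd $d$. By M\"obius inversion, the number of coprime pairs with $K\le r$ is a signed sum, over odd squarefree $d$, of the corresponding counts in $\Omega_{N/d}$. The terms with $d>\sqrt N$ contribute $O(N^{3/2})$. For $d\le\sqrt N$, the first part and (D2) give the Gaussian approximation with an error $O(N^2d^{-2}(1+\log d)/\sqrt{\log N})$. These errors add up to $O(N^2/\sqrt{\log N})$, and the number of coprime pairs is of order $N^2$.
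\end{proof}

\section{A Berry--Esseen theorem for a fixed prime denominator}\label{s5}

Here is the precise form of (I). It is essentially due to Moshchevitin, Murphy and Shkredov \cite{MMS,Shk}. Appendix~\ref{aB} proves the version we need. For a function $F$ on $\F_p$ and integers $d,H\ge1$, let $\overline F$ be the mean of $F$, and let
\[
\Delta(F):=\max_{1\le j\le H}\ \frac1p\sum_{a\in\F_p}|F(a+2dj)-F(a)| .
\]

\begin{pro}\label{P1}
There is $\kappa\in(0,1]$ with the following property. For every $d\ge1$, every prime $p$, every $H\le p^{1/100}$ and all $F,G:\F_p\to\mathbb C$ bounded by $1$,
\[
\Bigl|\frac1{p-1}\sum_{a\ne0}F(a)G(-1/a)-\overline F\,\overline G\Bigr|\le C_dH^{-\kappa}+\Delta(F)+\Delta(G).
\]
\end{pro}

\begin{theo}\label{T4}
For each cost $c(k)$ as in the Introduction, there are $\mu,\tau>0$ such that \eqref{BE1} holds for all primes $p\ge3$. Moreover $\operatorname{Var}K(a/p)\sim\tau^2\log p$ as $p\to\infty$.
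\end{theo}

\begin{proof}
For a word of digits $w=(a_1,\dots,a_n)$, let $q(w)=q_n$ be the denominator of $[0;a_1,\dots,a_n]$ and let $c(w):=\sum_ic(a_i)$. Recall that $q(w)$ is invariant under reversal of $w$, and that
\begin{equation}\label{cont}
q(w)q(w')\le q(ww')\le2q(w)q(w'),\qquad c(w)\le C(1+\log q(w)).
\end{equation}
The second bound follows from $q(w)\ge\prod a_i$ and $q(w)\ge2^{(n-1)/2}$. The open interval $I_w:=\{[0;a_1,\dots,a_n,t]:t>1\}$ has length $1/(q_n(q_n+q_{n-1}))$.

\medskip
\emph{First, we treat a random real number.} Take the letters
\[
(\alpha,\beta)\mapsto(\alpha+k\beta,\ \alpha+(k-1)\beta),\qquad k\ge1,
\]
with $E=[0,\log2]$, and start from $(\alpha_0,\beta_0,K_0)=(1,1,0)$. The series $\sum_kP_k$ telescopes to $1$. Moreover $|\phi_k'|=P_k\le1/2$ and $P_k\asymp k^{-2}$. The first two Perron roots are $(1+\sqrt5)/2$ and $1+\sqrt2$, which have no common positive power. So $(\mathcal M)$ holds. We have $(\alpha_n,\beta_n)=(q_n+q_{n-1},q_n)$, and the letters of the chain are distributed as the digits of a uniform $\omega\in(0,1)$.

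For $y\ge1$, let $J_y(\omega)$ be the cost of the longest word $w$ such that $\omega\in I_w$ and $|I_w|\ge e^{-y}$. Set $J_y(0)=0$. Then $0\le J_y\le Cy$ by \eqref{cont}, and $\{J_y\ge m\}=\{S_m\le y\}$ almost surely. Theorems~\ref{T1} and~\ref{T2}(a) give
\begin{equation}\label{half}
\cD(J_y;y/h,\sigma^2y/h^3)\le C/\sqrt y .
\end{equation}
Only values $m\le Cy$ matter, so Theorem~\ref{T2}(c) gives $\P\{|J_y-y/h|\ge r\sqrt y\}\le Ce^{-r/C}$. In particular
\begin{equation}\label{four}
\E[(J_y-y/h)^4]\le Cy^2 .
\end{equation}

\emph{Second, we bracket $K(a/p)$ by two such costs.} Let $p$ be large, and set
\[
H:=\lceil(\log p)^{2/\kappa}\rceil,\qquad M:=H(\log p)^2,\qquad y:=\log(p/M),\qquad U:=e^{y/2}.
\]
Of the two finite expansions of $a/p$, choose the one $[0;a_1,\dots,a_n]$ of even length, and put $b:=q_{n-1}$. Then $ab\equiv-1\pmod p$ and $b/p=[0;a_n,\dots,a_1]$.

This expansion has the cost $K(a/p)$, unless the last digit $a_\ell$ has been replaced by $(a_\ell-1,1)$. In that case the cost changes by $O(1+\log a_\ell)$. If $a_\ell>M$, then $b/p$ is within $1/M$ of $0$ or $1$. So the change is $O(\log M)$, except for $O(p/M)$ values of $a$.

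The endpoints of an interval $I_w$ with $|I_w|\ge e^{-y}$ have denominators less than $p$. Therefore $J_y(a/p)=c(w_1)$ and $J_y(b/p)=c(w_3)$, where $w_1$ is a proper prefix and $w_3$ a proper suffix of $(a_1,\dots,a_n)$, with $q(w_1),q(w_3)\le U$. These two words cannot cover the whole expansion, since \eqref{cont} would then give $p\le2U^2=2p/M$. Hence $(a_1,\dots,a_n)=w_1w_2w_3$ for some word $w_2$.

If $w_1$ has length $i$, its maximality gives $q_{i+1}>U/\sqrt2$. So $a/p$ is within $\sqrt2/(q_iU)$ of a fraction with denominator $q_i$. It follows that the number of $a$ with $q(w_1)<U/M$ is at most
\[
\sum_{q<U/M}(q+1)\Bigl(\frac{2\sqrt2\,p}{qU}+1\Bigr)=O(p/M).
\]
The same holds for $w_3$, because $a\mapsto b$ is a bijection. For the other values of $a$, \eqref{cont} gives $q(w_2)\le pM^2/U^2=M^3$, and so $c(w_2)=O(\log M)$. Altogether,
\begin{equation}\label{brack}
|K(a/p)-J_y(a/p)-J_y(b/p)|\le C\log M\quad\text{with probability }1-O(1/M).
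\end{equation}

\emph{Third, we decouple the two ends.} There are at most $2U^2$ non-empty words with $q(w)\le U$. So $J_y$ is a step function on $\R/\mathbb Z$ with $O(p/M)$ jump points. Let $F(a):=\chi(J_y(a/p))$, where $|\chi|\le1$. Then, for $d=1$,
\begin{equation}\label{slow}
\Delta(F)=O(H/M),\qquad \overline F=\E[\chi(J_y(\omega))]+O(1/M).
\end{equation}
For each $r$, write
\[
1_{\{J_y(a/p)+J_y(b/p)\le r\}}=\sum_k1_{\{J_y(a/p)=k\}}\,1_{\{J_y(b/p)\le r-k\}} .
\]
There are $O(\log p)$ terms, and Proposition~\ref{P1} applies to each of them. With $\omega,\omega'$ independent and uniform, we obtain
\[
\P\{J_y(a/p)+J_y(b/p)\le r\}=\P\{J_y(\omega)+J_y(\omega')\le r\}+O\bigl((H^{-\kappa}+H/M)\log p\bigr).
\]
The error is $O(1/\log p)$. Now use \eqref{half} and (D3), then \eqref{brack} and (D1), and finally (D2). Since $\log M=O(\log\log p)$, this proves \eqref{BE1}, with $\mu=2/h$ and $\tau^2=2\sigma^2/h^3$.

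All the costs involved are $O(\log p)$, and $M\ge(\log p)^2$. So \eqref{four}, \eqref{brack} and \eqref{slow} give $\E[(K(a/p)-\mu\log p)^4]=O((\log p)^2)$. The first two moments therefore converge in \eqref{BE1}, which gives the variance.
\end{proof}

For $c\equiv1$, L\'evy's theorem gives $h=\pi^2/(6\log2)$, and $\mu=12\log2/\pi^2$ is Heilbronn's constant.

\section{An example: modular symbols}\label{s6}

Let $f\ne0$ be a cusp form of weight $2$ for $\Gamma:=\Gamma_0(D)$, and let
\[
A_f(z):=\operatorname{Re}\Bigl(2\pi i\int_{i\infty}^zf(\zeta)\,d\zeta\Bigr),
\]
for $z$ in the upper half-plane $\mathbb H$ or $z$ rational. The values $A_f(a/q)$ are the modular symbols. Those of Mazur and Rubin \cite{MR} correspond to multiples of the newform of an elliptic curve. Put
\[
v_f:=\frac{8\pi^2}{\operatorname{vol}(\Gamma\backslash\mathbb H)}\int_{\Gamma\backslash\mathbb H}|f|^2\,dx\,dy .
\]

\begin{theo}\label{T5}
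Let $a$ be uniform in $\{1,\dots,p-1\}$. As $p\to\infty$ through the primes, $A_f(a/p)/\sqrt{\log p}$ converges in law to $\mathcal N(0,2v_f)$.
\end{theo}

\begin{proof}
We first show that, for $\omega$ uniform in $(0,1)$,
\begin{equation}\label{horo}
A_f(\omega+it)/\sqrt{\log(1/t)}\Longrightarrow\mathcal N(0,v_f)\qquad(t\to0).
\end{equation}
The argument is a standard one for windings; compare \cite{GLJ}. Let $Z_r$ be hyperbolic Brownian motion started at $\omega+i$, and let $r(t)$ be its hitting time of the height $t$. Since $\log\operatorname{Im}Z_r$ is a Brownian motion with drift $-1/2$, we have $r(t)\sim2\log(1/t)$ almost surely. By translation invariance, $\operatorname{Re}Z_{r(t)}$ is uniform modulo $1$.

The function $A_f$ is harmonic and $1$-periodic. So $A_f(Z_r)$ is a martingale, with bracket $4\pi^2\int_0^r(\operatorname{Im}Z_s)^2|f(Z_s)|^2ds$. The integrand is a bounded function on $\Gamma\backslash\mathbb H$. By the ergodic theorem, the bracket at time $r(t)$ is almost surely equivalent to $v_f\log(1/t)$. The Dubins--Schwarz representation now gives \eqref{horo}.

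Next, let $p\nmid D$, and choose $b$ with $Dab\equiv-1\pmod p$. The matrix
\[
\gamma:=\begin{pmatrix}Db&-(Dab+1)/p\\ Dp&-Da\end{pmatrix}\in\Gamma\begin{pmatrix}0&-1\\ D&0\end{pmatrix}
\]
sends $a/p+it$ to $b/p+i/(Dp^2t)$. Let $\tilde f$ be the image of $f$ under the Fricke involution. Then $\gamma^*(\tilde f\,dz)=f\,dz$ and $v_{\tilde f}=v_f$. Cutting the path of integration at the height $t_0:=1/(p\sqrt D)$, we get
\[
A_f(a/p)=A_f(a/p+it_0)-A_{\tilde f}(b/p+it_0).
\]
Both $A_f$ and $A_{\tilde f}$ are Lipschitz for the hyperbolic metric. With $H:=\lfloor\log p\rfloor$ and $t:=H^2/p$, this gives
\[
A_f(a/p)=A_f(a/p+it)-A_{\tilde f}(b/p+it)+O(\log\log p).
\]
Fix $\theta\in\R$, and define $F$ and $G$ on $\F_p$ by
\[
F(Da):=\exp\Bigl(\frac{i\theta A_f(a/p+it)}{\sqrt{\log p}}\Bigr),\qquad G(b):=\exp\Bigl(-\frac{i\theta A_{\tilde f}(b/p+it)}{\sqrt{\log p}}\Bigr).
\]
For $d=D$, the Lipschitz bound shows that $\Delta(F)$ and $\Delta(G)$ are $O(1/H)$. It also shows that $\overline F$ and $\overline G$ are within $O(H^{-2})$ of the corresponding integrals over $(0,1)$. By \eqref{horo}, both means tend to $e^{-v_f\theta^2/2}$. As $b=-1/(Da)$ in $\F_p$, Proposition~\ref{P1} shows that the characteristic function of $A_f(a/p)/\sqrt{\log p}$ tends to $e^{-v_f\theta^2}$.
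\end{proof}

\section{Conclusion}

Bracketing the cost by functionals of a Markov chain makes Dirichlet series and high-frequency operator bounds unnecessary. For the binary algorithm it gives the Gaussian law with the best possible rate. Combined with expansion, it removes the average over the denominator.

Three questions are not settled here. We do not treat composite denominators, for which one would need a version of Proposition~\ref{P1} modulo $q$. The bound \eqref{BE1} exceeds the best conceivable one by a factor $\log\log p$, which comes from the discarded middle word $w_2$. Theorem~\ref{T5} comes with no rate.

\appendix

\section{Proof of Lemma \ref{L2}}\label{aA}

By (M2) and Jensen's inequality, there are $\varrho_1<1$ and a compact set $E_0$ outside which $QW\le\varrho_1W$. Hence $Q^nW\le\varrho_1^nW+C$, and similarly $Q^nV\le CV$.

Set $\widetilde Qf:=\sum_gP_g|\phi_g'|\,f\circ\phi_g$, so that $\widetilde Q\le Q$. By \eqref{lip}, the series defining $\widetilde Q1$ converges locally uniformly. So (M1) gives $\widetilde Q1\le1-\eta$ on $E_0$, for some $\eta>0$. For a large constant $A$, we then have $\widetilde Q(A+W)\le(1-\eta/2)A$ on $E_0$. Outside $E_0$,
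\[
\widetilde Q(A+W)\le A+\varrho_1W\le\frac{A+\varrho_1}{A+1}\,(A+W).
\]
Therefore $\widetilde Q^nW\le C\varrho_2^nW$ for some $\varrho_2\in[\varrho_1,1)$.

Let $|z|\le1$. Writing $Q(0,z)^n$ as a sum over words of length $n$ and using \eqref{lip}, we get
\[
|Q(0,z)^nf|\le Q^n|f|,\qquad|(Q(0,z)^nf)'|\le Q^n|f|+\widetilde Q^n|f'| .
\]
In particular $Q$ is power-bounded on $\cB$. Put $|f|_V:=\sup|f|/V$. Where $W\ge C\varrho_1^{-n}$, we have $Q^n|f|\le2\varrho_1^n\|f\|W$. Elsewhere, $Q^n|f|\le C|f|_VV\le C_n|f|_V$. Thus
\[
\|Q(0,z)^nf\|\le C\varrho_2^n\|f\|+C_n|f|_V .
\]
By Ascoli's theorem, the unit ball of $\cB$ is totally bounded for $|\cdot|_V$. Hennion's theorem \cite{Hen} states that these two properties imply that the essential spectral radius is at most $\varrho_2$.

Now let $Qf=\zeta f$ with $|\zeta|=1$. From $|f|\le Q^n|f|$ we see that $f$ is bounded. Let $\Delta$ be the diameter of its range. Choose a compact interval $E_1$, of length $L$, such that $\liminf_nQ^n(x,E_1)>1/2$ for all $x$. For $x<x'$ in $E_1$ and every word $g$, \eqref{lip} gives $P_g(x')\ge e^{-L}P_g(x)$. It also gives
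\[
\sum_{g\text{ of length }n}P_g(x)\,|f(\phi_g(x))-f(\phi_g(x'))|\le e^L\int_x^{x'}\widetilde Q^n|f'|\longrightarrow0 .
\]
Since $|f(x)-f(x')|=|Q^nf(x)-Q^nf(x')|$, it follows that $|f(x)-f(x')|\le(1-e^{-L})\Delta$ on $E_1$. Two independent chains started at arbitrary points both lie in $E_1$ at any large time with probability at least $1/4$. Hence $\Delta\le(1-e^{-L}/4)\Delta$. So $f$ is constant, and $\zeta=1$ unless $f=0$.

As $Q$ is power-bounded, the eigenvalue $1$ is simple, and $Q^n$ converges exponentially fast to a projection onto the constants. The bound $Q^nV\le CV$ gives tightness and the uniform integrability of $W$. So this projection is integration against an invariant probability $\pi$ with $\pi(V)<\infty$. \qed

\section{Proof of Proposition \ref{P1}}\label{aB}

Let $\mathbf G:=\mathrm{SL}_2(\F_p)$, with norms taken for the counting measure. We use the flattening lemma of Bourgain and Gamburd \cite[Proposition 2]{BG}:

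\begin{quote}
\emph{For $0<\gamma<3/4$ there is $\varepsilon>0$ such that the following holds for large $p$. If $\eta$ is a symmetric probability on $\mathbf G$ with $\|\eta\|_\infty<p^{-\gamma}$, $\|\eta\|_2>p^{-3/2+\gamma}$, and $\eta*\eta(\mathbf G_0)<p^{-\gamma}$ for every proper subgroup $\mathbf G_0$, then $\|\eta*\eta\|_2<p^{-\varepsilon}\|\eta\|_2$.}
\end{quote}

We may assume that $H$, and hence $p$, is large in terms of $d$. The matrices $u:=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $l:=\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ freely generate a free group. So do the matrices $g_j:=u^{dj}l^{-dj}$, $1\le j\le H$, because a reduced word in the $g_j$ gives a non-empty alternating word in $u$ and $l$. Each $g_j^{\pm1}$ has norm at most $H^3$.

Let $\vartheta$ be the uniform measure on the $g_j$, and let $\check\vartheta$ be its image under inversion. Put
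\[
m:=\Bigl\lfloor\frac{\log p}{100\log H}\Bigr\rfloor\ge1,\qquad\eta:=(\check\vartheta*\vartheta)^{*m},
\]
so that $p^{1/200}\le H^m\le p^{1/100}$. By Kesten's theorem \cite{Kes}, $\sum_j(g_j+g_j^{-1})$ has norm $2\sqrt{2H-1}$ in the regular representation of the free group. Hence the atoms of $\eta$ and of $\eta*\eta$ are at most $(8/H)^m$ and $(8/H)^{2m}$, respectively. Reduction modulo $p$ is injective on words of length at most $4m$. So $\|\eta\|_\infty\le p^{-1/400}$ on $\mathbf G$.

Let $\mathbf G_0$ be a proper subgroup, and let $\Sigma$ be the set of reduced words of length at most $4m$ whose image modulo $p$ lies in $\mathbf G_0$. By Dickson's classification, either $|\mathbf G_0|\le120$, or $\mathbf G_0$ has a subgroup of index at most $2$ with a common eigenvector over $\F_{p^2}$. In the second case, for $g,g'\in\Sigma$, the commutator of $g^2$ and $g'^2$ has trace $2$ modulo $p$. Its norm is at most $H^{96m}\le p^{0.96}$, so its trace equals $2$. Then $g^2$ and $g'^2$ have a common complex eigenvector and generate a solvable group. In a free group this forces $g$ and $g'$ to commute. Thus $\Sigma$ lies in a cyclic group, and $|\Sigma|\le8m+1$. In both cases
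\[
\eta*\eta(\mathbf G_0)\le(8m+120)\,p^{-1/200}\le p^{-1/400}.
\]
By symmetry, $\eta$ gives mass at most $p^{-1/800}$ to each coset of $\mathbf G_0$. The same is then true of all its convolution powers.

We can therefore iterate the flattening lemma with $\gamma=10^{-3}$. This gives an absolute constant $r$ such that $\|\eta^{*r}\|_2\le p^{-3/2+\gamma}$. A non-trivial irreducible representation $\varpi$ of $\mathbf G$ has dimension at least $(p-1)/2$. By Plancherel's formula,
\[
\tfrac{p-1}2\,\|\varpi(\vartheta)\|^{4mr}\le|\mathbf G|\,\|\eta^{*r}\|_2^2\le p^{2\gamma}.
\]
Hence $\|\varpi(\vartheta)\|^{4mr}\le p^{-1/2}\le H^{-50m}$, and so $\|\varpi(\vartheta)\|\le H^{-\kappa}$ with $\kappa:=\min(1,12/r)$. In particular, the operator $F\mapsto H^{-1}\sum_jF\circ g_j$ has norm at most $H^{-\kappa}$ on mean-zero functions on the projective line over $\F_p$.

Extend $F$ and $G$ by $0$ at $\infty$, and put $\iota(a):=-1/a$. For each $j\le H$, the sum $\sum_aF(a)G(\iota a)$ differs by at most $p(\Delta(F)+\Delta(G))$ from
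\[
\sum_aF(u^{dj}a)\,G(u^{-dj}\iota a)=\sum_aF(g_ja)\,G(\iota a),
\]
where we used $u^{-dj}\iota=\iota\,l^{dj}$. The average of the right-hand side over $j$ equals $\frac1{p+1}\sum F\sum G+O(pH^{-\kappa})$. Division by $p-1$ completes the proof. \qed

\end{document}
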